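\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\RP}{{\mathbb{RP}^1}}
\newcommand{\CP}{{\mathbb{CP}^1}}
\newcommand{\SL}{{\mathrm{SL}}}
\newcommand{\loc}{{\mathrm{loc}}}
\newcommand{\tr}{\operatorname{Tr}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\CZ}{{\mathcal Z}}
\newcommand{\CF}{{\mathcal F}}
\newcommand{\CU}{{\mathcal U}}
\newcommand{\CB}{{\mathcal B}}
\newcommand{\CN}{{\mathcal N}}
\newcommand{\CW}{{\mathcal W}}
\newcommand{\eps}{\varepsilon}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{coro}[lemma]{Corollary}
\newtheorem*{problem}{Problem}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\begin{document}

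\title[Zeros of the Lyapunov Exponent]{Schr\"odinger Operators Over Subshifts of Finite Type:\\ The Zero Set of the Lyapunov Exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We study discrete Schr\"odinger operators whose potentials come from a H\"older continuous function on a subshift of finite type. Avila, Damanik, and Zhang proved that the Lyapunov exponent vanishes only on a discrete set of energies, provided that the shift has a fixed point. We prove that this set is finite, with no need for a fixed point, whenever the potential is not periodic and a bunching condition holds in one of the two time directions. The condition is automatic for expanding maps. For the doubling map we obtain finiteness and Anderson localization for every non-constant H\"older function and every non-zero coupling. We also show that neither improvement holds for general H\"older functions. Every infinite irreducible subshift of finite type carries a non-periodic one whose exponent has infinitely many zeros. If there is no fixed point, it carries one whose exponent vanishes on an interval. In particular, exponentially mixing potentials of positive entropy can have absolutely continuous spectrum.
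\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

\subsection{Statement of Results}

Let $(\Omega,T)$ be an infinite irreducible subshift of finite type and let $f:\Omega\to\R$ be H\"older continuous. This paper concerns the operators
$$
[H_\omega u](n)=u(n+1)+u(n-1)+f(T^n\omega)u(n),\qquad \omega\in\Omega,
$$
in $\ell^2(\Z)$. Their transfer matrices are the iterates $A^E_n(\omega)=A^E(T^{n-1}\omega)\cdots A^E(\omega)$ of the cocycle
$$
A^E(\omega)=\begin{pmatrix}E-f(\omega)&-1\\1&0\end{pmatrix}.
$$
Given a fully supported ergodic probability measure $\mu$, let $\Sigma$ be the almost sure spectrum, let $\hat\Sigma$ be its convex hull, and put
$$
L(E)=\lim_{n\to\infty}\frac1n\int\log\|A^E_n(\omega)\|\,d\mu(\omega),\qquad \CZ_f=\{E\in\R:L(E)=0\}.
$$
We call $f$ \emph{periodic} if $f\circ T^k=f$ for some $k\ge1$. In that case $\CZ_f=\Sigma$ is a union of intervals. If $T$ is topologically mixing, for instance if it has a fixed point, then only the constants are periodic.

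Early results on the size of $\CZ_f$ required small coupling \cite{CS,BS} or special sampling functions \cite{Z2}, or showed that $\CZ_f$ is a null set \cite{DK}. The general theorem is due to Avila, Damanik, and Zhang \cite[Theorem~1.1]{ADZ1}: \emph{if $\mu$ has a local product structure, $T$ has a fixed point, and $f$ is not constant, then $\CZ_f$ is discrete}, that is, each of its points is isolated. Under the same hypotheses they obtain finiteness if $f$ is locally constant or globally bunched \cite[Theorem~1.2]{ADZ1}, and for these two classes, with $\|f\|_\infty$ small in the second, they prove localization in \cite{ADZ2}. See \cite{DGK} for block factors of independent variables and \cite{PWP} for monotone potentials over the doubling map. These results leave two questions.

\begin{problem}
Let $\mu$ have a local product structure and let $f$ be H\"older continuous and not periodic. Must $\CZ_f$ be finite? Can one dispense with the fixed point?
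\end{problem}

We show that both answers are positive under a one-sided condition on $f$, and that both are negative in general. The metric on $\Omega$ is $d(\omega,\omega')=e^{-\min\{|n|:\,\omega_n\ne\omega_n'\}}$. It is an ultrametric, so the spaces $C^\beta(\Omega,\R)$ of $\beta$-H\"older functions are meaningful for all $\beta>0$.

\begin{definition}\label{d:half}
A H\"older continuous $f$ is \emph{$s$-bunched} if there are $\beta,C>0$ such that
\begin{itemize}
\item[(i)] $|f(\omega)-f(\omega')|\le Cd(\omega,\omega')^\beta$ whenever $\omega_n=\omega_n'$ for all $n\ge0$;
\item[(ii)] for each $E\in\hat\Sigma$ there is $n\ge1$ with $\sup_\omega\|A^E_n(\omega)\|^2<e^{\beta n}$.
\end{itemize}
It is \emph{$u$-bunched} if the same holds with $n\le 0$ in (i), and \emph{half bunched} if it is $s$-bunched or $u$-bunched.
\end{definition}

The globally bunched functions of \cite{ADZ1} are those for which (ii) holds with $\beta$ a H\"older exponent of $f$, so they are half bunched. If (i) holds for every $\beta$, then (ii) is automatic. This covers locally constant functions. It also covers \emph{every} H\"older function of $(\omega_n)_{n\ge0}$, whatever its size, which is the case that arises from expanding maps.

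\begin{theorem}\label{t:finite}
Let $\mu$ be ergodic and fully supported, with a local product structure. If $f$ is half bunched and not periodic, then $L$ is positive and continuous at all but finitely many points of $\R$. In particular, $\CZ_f$ is finite.
\end{theorem}

The next theorem shows that no fixed rate $\beta$ in (i) suffices without (ii), even on the full shift.

\begin{theorem}\label{t:infinite}
For every $\beta>0$ there is a non-periodic $f\in C^\beta(\Omega,\R)$ such that $\CZ_f$ is infinite for every fully supported ergodic measure.
\end{theorem}

Without a fixed point, discreteness fails as well.

\begin{theorem}\label{t:interval}
Suppose $T$ has no fixed point. For every $\beta>0$ there are a non-periodic $f\in C^\beta(\Omega,\R)$ and a non-empty open interval $I$ such that $\sup_{n\in\Z}\|A^E_n(\omega)\|<\infty$ for all $E\in I$ and $\omega\in\Omega$. Hence $I\subseteq\CZ_f$ for every ergodic measure, $I\subseteq\sigma(H_\omega)$ for every $\omega$, and the spectrum of every $H_\omega$ is purely absolutely continuous in $I$.
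\end{theorem}

Together with \cite[Theorem~1.1]{ADZ1}, this gives an equivalence.

\begin{coro}\label{c:iff}
Let $\mu$ be as in Theorem~\ref{t:finite}. Then $\CZ_f$ is discrete for every non-periodic H\"older continuous $f$ if and only if $T$ has a fixed point.
\end{coro}

Finally, the proof of Theorem~\ref{t:finite} supplies the input for the localization criterion of \cite{ADZ2}.

\begin{theorem}\label{t:loc}
Let $\mu$ be the equilibrium state of a H\"older continuous function, and let $f$ be half bunched and not periodic. Then for $\mu$-almost every $\omega$, $H_\omega$ has pure point spectrum with exponentially decaying eigenfunctions.
\end{theorem}

\begin{remark}
(a) If $T$ has a fixed point and $\mu$ has a local product structure, then the set $\CZ_f$ in Theorem~\ref{t:infinite} is infinite, bounded, and discrete. So $L$ is positive at its accumulation points, and is discontinuous there as a function of the energy.

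(b) The examples use clopen subsets of $\Omega$. We do not decide whether $\CZ_f$ can be infinite for a non-constant H\"older function on the torus, sampled along the cat map. Theorem~\ref{t:finite} excludes this only for half bunched functions.

(c) Theorem~\ref{t:loc} is the only statement that relies on the preprint \cite{ADZ2}.
\end{remark}

\subsection{Strategy of Proofs}

Theorem~\ref{t:finite} builds on the scheme of \cite{ADZ1}. There, the invariance principle \cite{L,BGV,V1,AV} and the conformal barycenter \cite{DE} attach invariant directions to each zero of $L$. These are then continued analytically in $E$ near a periodic orbit with small exponent, which is provided by \cite{K}. Two further ideas are needed.

First, zeros of $L$ may accumulate at an energy $E_0$ with $L(E_0)>0$, where \cite{K} gives no such orbit. We therefore work with a closed set $\CF\supseteq\CZ_f$, defined through $s$-states as in work on continuity of exponents \cite{BBB,FM}. If $E_0\in\CF$ and $L(E_0)>0$, the unstable direction turns out to be continuous. Since $A^{E_0}$ is not uniformly hyperbolic, this forces periodic orbits with small exponent after all.

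Second, we replace the fixed point by a scattering argument. If $\CF\cap\Sigma$ is infinite, then the potentials homoclinic to a periodic one are reflectionless on an interval. The stable holonomy carries this information around all of $\hat\Sigma$, and Liouville's theorem shows that these potentials are periodic.

For Theorem~\ref{t:infinite} we place sparse wells of infinitely many types in a flat background, and we tune all wells of the $n$th type to exact resonance at an energy $E_n$. That rare cylinders can destroy a large exponent is known from the example of Bocker and Viana \cite{BV}. Here this must happen along the energy axis of one fixed potential. For Theorem~\ref{t:interval} we cut orbits into blocks of length $2$ or $3$. Each block carries two parameters, and the implicit function theorem shows that two parameters suffice to cancel reflection on a whole band.

Section~\ref{s:prelim} collects preliminaries and Section~\ref{s:inv} constructs the invariant sections. Theorem~\ref{t:finite} is proved in Section~\ref{s:pos}, Theorems~\ref{t:infinite} and~\ref{t:interval} in Section~\ref{s:van}, and Theorem~\ref{t:loc} in Section~\ref{s:ldt}. Section~\ref{s:appl} treats concrete models.

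\section{Preliminaries}\label{s:prelim}

\subsection{The Setting}

As usual, we take $\Omega$ to be defined by a transition matrix, and $(T\omega)_n=\omega_{n+1}$. The \emph{future} of $\omega$ is $(\omega_n)_{n\ge0}$ and its \emph{past} is $(\omega_n)_{n\le0}$. The sets $W^s_\loc(\omega)$ and $W^u_\loc(\omega)$ consist of the points with the same future, respectively the same past, as $\omega$. Let $\Omega^+$ be the space of futures and $\mu^+$ the image of $\mu$ in it. Each cylinder $[j]=\{\omega_0=j\}$ is the product of a set of pasts and a set of futures. The measure $\mu$ has a \emph{local product structure} if its restriction to each $[j]$ is equivalent to the product of its two marginals.

A \emph{homoclinic loop} at a periodic point $p$ is a pair $(\omega,\ell)$ with $\ell\ge1$, $\omega\in W^u_\loc(p)$, and $T^\ell\omega\in W^s_\loc(p)$. By irreducibility, every admissible word occurs in $\omega_0\cdots\omega_{\ell-1}$ for some loop. Since $\Omega$ is infinite, there are loops with $\omega$ not periodic.

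For a cocycle $A$ we write $A_{-n}(\omega)=A_n(T^{-n}\omega)^{-1}$. We denote by $L(E,p)$ the exponent of $A^E$ along the periodic orbit of $p$.

\subsection{Spectra and Weyl Directions}\label{ss:spec}

We use the following standard facts; see \cite{DF,Z1}.

(a) We have $\sigma(H_\omega)\subseteq\Sigma$ for all $\omega$. If the orbits of the points of $X\subseteq\Omega$ have dense union, then $\bigcup_{\omega\in X}\sigma(H_\omega)$ is dense in $\Sigma$.

(b) We have $E\notin\Sigma$ if and only if there is $c>0$ with $\|A^E_n(\omega)\|\ge ce^{cn}$ for all $\omega$ and $n\ge1$. The function $L$ is positive and continuous off $\Sigma$.

(c) If $p$ has period $r$, then $\Delta(E)=\tr A^E_r(p)$ is a monic polynomial of degree $r$, and $\sigma(H_p)$ is the closure of $\{E\in\R:|\Delta(E)|<2\}$. For $E\in\C\setminus\sigma(H_p)$ the eigenvalues of $A^E_r(p)$ are $\lambda(E)^{\pm1}$, where $\lambda$ is holomorphic, $|\lambda|>1$, and $\lambda(E)/E^r\to1$ as $E\to\infty$.

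(d) For $E\in\C\setminus\Sigma$, the initial data $(u(0),u(-1))$ of the solutions of $H_\omega u=Eu$ that are square summable at $\pm\infty$ form two distinct lines $w^\pm(E,\omega)\in\CP$, holomorphic in $E$. For large $|E|$ they are spanned by $v^-=(1,m_-)$ and $v^+=(m_+,1)$, where $m_\pm(E,\omega)=E^{-1}+O(E^{-2})$. Moreover,
\begin{equation}\label{e:weyl}
A^E(\omega)v^-(\omega)=\frac{v^-(T\omega)}{m_-(T\omega)},\qquad A^E(\omega)v^+(\omega)=m_+(\omega)v^+(T\omega).
\end{equation}
In particular $1/m_-(E,T\omega)=E-f(\omega)-m_-(E,\omega)$. So the function $m_-(\cdot,\omega)$ determines $f(T^{-k}\omega)$ for all $k\ge1$.

\subsection{Reduction to a One-Sided Cocycle}\label{ss:red}

Reversing time exchanges $s$-bunching and $u$-bunching. It reverses the order of the factors in transfer matrices, which does not change their norms. So whenever $f$ is half bunched we may and do assume that it is $s$-bunched.

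By compactness, there are $\theta<\beta$ and a complex $\eps$-neighborhood $\CU$ of $\hat\Sigma$ such that $\|A^E_n(\omega)\|^2\le Ce^{\theta n}$ for $E\in\CU$ and $n\ge0$. Put $J=\CU\cap\R$. For $\omega'\in W^s_\loc(\omega)$, consecutive terms of the sequence $A^E_n(\omega')^{-1}A^E_n(\omega)$ differ by $O(e^{(\theta-\beta)n})$. Its limit $H^s_{\omega,\omega'}$ is therefore bounded and holomorphic in $E\in\CU$, and
$$
H^s_{\omega',\omega''}H^s_{\omega,\omega'}=H^s_{\omega,\omega''},\qquad A^E(\omega')H^s_{\omega,\omega'}=H^s_{T\omega,T\omega'}A^E(\omega).
$$
Fix one past ending in $j$ for each symbol $j$, and let $\varphi(\omega)$ be the point with this past and with the future of $\omega$. Set $B^E(\omega)=H^s_{\omega,\varphi(\omega)}$ and
$$
\hat A^E(\omega)=B^E(T\omega)A^E(\omega)B^E(\omega)^{-1}=H^s_{T\varphi(\omega),\varphi(T\omega)}A^E(\varphi(\omega)).
$$
Then $\hat A^E$ depends only on the future, is holomorphic in $E\in\CU$, and is real for $E\in J$. If $f$ is $\alpha$-H\"older, comparison with the $n$th term of the defining sequence gives
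$$
\|B^E(\omega)-B^E(\omega')\|\le e^{Cn}d(\omega,\omega')^\alpha+Ce^{(\theta-\beta)n}\quad\text{for all }n\ge1.
$$
Optimizing in $n$, we find $\gamma>0$ such that $\hat A^E$ is $\gamma$-H\"older, uniformly in $E\in\CU$. We fix this $\gamma$.

\subsection{Unstable Holonomies}

These exist only along pasts with slow growth. The following lemma is standard; compare \cite{V1,ADZ1}.

\begin{lemma}\label{l:hol}
Let $A:\Omega\to\SL(2,\C)$ be $\gamma$-H\"older and let $0<\vartheta<\gamma$. Suppose that $\|A_{-k}(\omega)\|^2\le Ke^{\vartheta k}$ for all $k\ge0$. Then for $\omega'\in W^u_\loc(\omega)$ the matrices $H^{u,k}_{\omega,\omega'}=A_{-k}(\omega')^{-1}A_{-k}(\omega)$ converge to a limit $H^u_{\omega,\omega'}$, and
$$
\|H^{u,k}_{\omega,\omega'}-I\|\le Cd(\omega,\omega')^\gamma\quad\text{for all }k.
$$
The constant $C$ and the rate of convergence depend only on $K$, $\gamma-\vartheta$, and the H\"older norm of $A$.
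\end{lemma}

\begin{proof}
We have $H^{u,k+1}_{\omega,\omega'}=H^{u,k}_{\omega,\omega'}(I+\delta_k)$ with
$$
\delta_k=A_{-k}(\omega)^{-1}\big[A(T^{-k-1}\omega')A(T^{-k-1}\omega)^{-1}-I\big]A_{-k}(\omega),
$$
and $\|\delta_k\|\le CKe^{(\vartheta-\gamma)k}d(\omega,\omega')^\gamma$ is summable.
\end{proof}

It follows that the hypothesis holds on all of $W^u_\loc(\omega)$, with a larger $K$. From the definition,
\begin{equation}\label{e:hu}
H^u_{\omega',\omega''}H^u_{\omega,\omega'}=H^u_{\omega,\omega''},\qquad A_{-k}(\omega')H^u_{\omega,\omega'}=H^u_{T^{-k}\omega,T^{-k}\omega'}A_{-k}(\omega).
\end{equation}
In particular, $\omega'\mapsto H^u_{\omega,\omega'}$ is $\gamma$-H\"older on $W^u_\loc(\omega)$. From now on, $H^u$ always refers to $\hat A^E$.

\section{Invariance Principle and Continuous Sections}\label{s:inv}

In this section and the next, $\mu$ is as in Theorem~\ref{t:finite} and $f$ is $s$-bunched.

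\subsection{The Exceptional Set}

We use Ledrappier's invariance principle \cite{L}, in the following form; see also \cite{AV}.

\begin{prop}\label{p:led}
Let $R$ be an invertible ergodic transformation of a Lebesgue probability space $(X,\nu)$. Let $\CB$ be a $\sigma$-algebra such that $R^{-1}\CB\subseteq\CB$ and the $R^n\CB$ generate the full $\sigma$-algebra. Let $C:X\to\SL(2,\R)$ be $\CB$-measurable, with $\log\|C\|$ integrable and with zero Lyapunov exponent. Then the disintegration of every $(R,C)$-invariant probability measure on $X\times\RP$ that projects to $\nu$ is $\CB$-measurable mod $0$.
\end{prop}

An \emph{$s$-state} at $E\in J$ is a $(T,\hat A^E)$-invariant probability measure $m$ on $\Omega\times\RP$ that projects to $\mu$ and whose disintegration $\{m_\omega\}$ depends only on the future. Its \emph{exponent} is $\int\log\|\hat A^E(\omega)v\|\,dm(\omega,v)$, where $v$ is represented by a unit vector. Define
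$$
\CF=\{E\in J:\text{there is an $s$-state at $E$ with non-negative exponent}\}.
$$
When $L(E)>0$, we write $\xi^u,\xi^s$ for the Oseledets directions of $\hat A^E$.

\begin{lemma}\label{l:states}
{\rm(a)} The set $\CF$ is closed in $J$ and contains $\CZ_f$.

{\rm(b)} If $E\in\CF$ and $L(E)>0$, then $\xi^u$ depends only on the future, mod $0$.

{\rm(c)} If $E\in J\setminus\CF$, there is exactly one $s$-state at $E$, and its exponent is $-L(E)$. The function $L$ is continuous on $J\setminus\CF$.
\end{lemma}

\begin{proof}
Let $m_n$ be $s$-states at $E_n\to E\in J$, and suppose $m_n\to m$ weakly. Then $m$ is invariant and the exponents converge. All these measures project to $\mu$, so $\int g(\omega)\phi(v)\,dm_n\to\int g(\omega)\phi(v)\,dm$ for $g\in L^1(\mu)$ and $\phi\in C(\RP)$. A disintegration depends only on the future exactly when these integrals are unchanged on replacing $g$ by its conditional expectation given the future. Hence $m$ is an $s$-state, and $\CF$ is closed. If $L(E)=0$, every invariant measure projecting to $\mu$ has exponent $0$, and it is an $s$-state by Proposition~\ref{p:led}. This proves (a).

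If $L(E)>0$, the invariant measures projecting to $\mu$ are given by $m_\omega=a\delta_{\xi^u(\omega)}+(1-a)\delta_{\xi^s(\omega)}$ with a constant $a\in[0,1]$; see \cite[Chapter~5]{V2}. The exponent is $(2a-1)L(E)$, and $\xi^s$ depends only on the future. So $a=0$ always gives an $s$-state. Some $a>0$ gives one if and only if $\xi^u$ depends only on the future, and then so does $a=1$. This proves (b) and the first claim in (c). Continuity follows from uniqueness and the first paragraph.
\end{proof}

\subsection{H\"older Continuous Sections}

\begin{lemma}\label{l:section}
Let $E\in\CF$. There is a map $Z$ from $\Omega$ to the subsets of $\CP$ with one or two elements, which depends only on the future, is $\gamma$-H\"older for the Hausdorff distance, and satisfies
$$
\hat A^E(\omega)Z(\omega)=Z(T\omega)\quad\text{for all }\omega\in\Omega.
$$
If $L(E)>0$, then $Z=\{\xi^u\}$ almost everywhere.
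\end{lemma}

\begin{proof}
Write $A=\hat A^E$ and $L=L(E)$. Since $\mu$ has full support, it suffices to find a measurable invariant $Z$ that depends only on the future and has a $\gamma$-H\"older version on each cylinder $[j]$.

\emph{Case 1: $L=0$.} Let $m$ be an $s$-state. For a probability measure $\nu$ on $\RP$, let $Z(\nu)$ be the set of its atoms of mass at least $1/2$, if there are any. Otherwise let $Z(\nu)$ consist of the conformal barycenter of $\nu$, a point of the upper half-plane. By \cite[Proposition~1]{DE}, $Z(g_*\nu)=gZ(\nu)$ for $g\in\SL(2,\R)$. Put $Z(\omega)=Z(m_\omega)$.

Let $X$ be the set of $\omega$ such that $\|A_{-k}(\omega')\|^2\le Ke^{\gamma k/2}$ for all $k\ge0$ and $\omega'\in W^u_\loc(\omega)$. Membership in $X$ depends only on the past. By Lemma~\ref{l:hol}, $\mu(X)\to1$ as $K\to\infty$. Fix $K$ with $\mu(X\cap[j])>0$ for all $j$.

Let $R\omega=T^{-\tau(\omega)}\omega$ be the first return map of $T^{-1}$ to $X$, and let $C(\omega)=A_{-\tau(\omega)}(\omega)$. By Kac's formula, $\log\|C\|$ is integrable and $C$ has zero exponent. The return time $\tau$ depends only on the past. So the $\sigma$-algebra $\CB$ of the past, restricted to $X$, satisfies the first two hypotheses of Proposition~\ref{p:led}.

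Fix one future starting with $j$ for each $j$, and let $\psi(\omega)$ be the point with this future and with the past of $\omega$. The map $G(\omega)=H^u_{\omega,\psi(\omega)}$ is bounded on $X$. By \eqref{e:hu},
$$
G(R\omega)C(\omega)G(\omega)^{-1}=H^u_{R\psi(\omega),\psi(R\omega)}C(\psi(\omega)),
$$
which is $\CB$-measurable. Proposition~\ref{p:led} applies to this cocycle. It shows that $G(\omega)_*m_\omega=\nu_x$ almost everywhere on $X$, where $\nu_x$ depends only on the past $x$ of $\omega$.

By the local product structure and Fubini's theorem, for each $j$ there is a single past $x$ such that
$$
Z(y)=H^u_{\psi(x,y),(x,y)}Z(\nu_x)
$$
for $\mu^+$-almost every future $y$ starting with $j$. The point $\psi(x,y)$ does not depend on $y$, so the right-hand side is $\gamma$-H\"older in $y$.

\emph{Case 2: $L>0$.} Put $Z=\{\xi^u\}$. By Lemma~\ref{l:states}(b) and Fubini's theorem, for each $j$ there is a past $x$ such that, for $\mu^+$-almost every $y$ starting with $j$, the point $(x,y)$ is Oseledets regular and $Z(y)=\{\xi^u(x,y)\}$. Fix one such point $\omega=(x,y)$. It suffices to construct a $\gamma$-H\"older line field on $W^u_\loc(\omega)$ whose vectors decay exponentially under backward iteration.

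Take non-zero $v^u\in\xi^u(\omega)$ and $v^s\in\xi^s(\omega)$. Let $C_k$ be the matrix with columns $e^{kL}A_{-k}(\omega)v^u$ and $e^{-kL}A_{-k}(\omega)v^s$. Its determinant is constant and $\|C_k^{\pm1}\|=e^{o(k)}$. For $\omega'\in W^u_\loc(\omega)$ put $D_k(\omega')=C_k^{-1}A(T^{-k-1}\omega')C_{k+1}$. Then
$$
D_k(\omega)=\operatorname{diag}(e^L,e^{-L}),\qquad \|D_k(\omega')-D_k(\omega'')\|\le Ce^{-\gamma k/2}d(\omega',\omega'')^\gamma.
$$
So there is $k_0$ such that, for $k\ge k_0$, every $D_k(\omega')$ maps the cone $\{|v_2|\le|v_1|\}$ into itself, contracts slopes in it by $e^{-L}$, and multiplies $|v_1|$ by at least $e^{L/2}$. The images of the cone under $D_{k_0}(\omega')\cdots D_k(\omega')$ shrink to a line. Summing a geometric series shows that its slope is $\gamma$-H\"older in $\omega'$. Its image under $A_{-k_0}(\omega')^{-1}C_{k_0}$ is the required line field.
\end{proof}

\section{Positivity of the Lyapunov Exponent}\label{s:pos}

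\subsection{Periodic Orbits With Small Exponent}

\begin{lemma}\label{l:small}
If $E\in\CF\cap\Sigma$, there are periodic points $p$ with $L(E,p)$ arbitrarily small.
\end{lemma}

\begin{proof}
By \cite[Theorem~1.4]{K}, the exponent of a H\"older cocycle over $(\Omega,T)$ with respect to an ergodic measure is a limit of exponents of periodic orbits. This settles the case $L(E)=0$.

If $L(E)>0$, then $Z$ is a continuous invariant field of real lines. Put $h(\omega)=\log\|\hat A^E(\omega)v\|$ for a unit vector $v\in Z(\omega)$. Then $h$ is continuous and $\int h\,d\mu=L(E)>0$. Suppose that $\int h\,d\nu>0$ for all invariant probability measures $\nu$. Then the Birkhoff sums of $h$ grow linearly, uniformly on $\Omega$, and so $E\notin\Sigma$ by Subsection~\ref{ss:spec}(b). This is excluded, so by convexity $\int h\,d\nu=0$ for some invariant $\nu$. The measures $\nu_p$ carried by periodic orbits are dense among invariant measures \cite{Sig}, and $L(E,p)=|\int h\,d\nu_p|$.
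\end{proof}

\subsection{Finiteness of the Exceptional Set}

\begin{prop}\label{p:main}
If $\CF\cap\Sigma$ is infinite, then $f$ is periodic.
\end{prop}

\begin{proof}
Let $E_n\in\CF\cap\Sigma$ be distinct and converge to $E_0$, and let $Z_n$ be the section that Lemma~\ref{l:section} gives at $E_n$. By Lemma~\ref{l:states}(a), $E_0\in\CF\cap\Sigma$. By Lemma~\ref{l:small} there is a point $p$, of period $r$, with $2L(E_0,p)<\gamma$. Hence there are $\vartheta<\gamma$, $K$, and an open disk $D\subseteq\CU$ centered at $E_0$ such that
$$
\|\hat A^E_{-k}(T^jp)\|^2\le Ke^{\vartheta k}\quad\text{for }E\in D,\ k\ge0,\ j\in\Z.
$$
Put $P(E)=\hat A^E_r(p)$, so that $\tr P=\Delta$. We may assume that $E_n\in D$ and $\Delta(E_n)\notin\{0,\pm2\}$ for all $n\geq1$. For a homoclinic loop $(\omega,\ell)$ at $p$, put $\omega'=T^\ell\omega$ and
$$
M(E)=\hat A^E_\ell(\omega)H^u_{p,\omega}.
$$
By Lemma~\ref{l:hol}, $M:D\to\SL(2,\C)$ is holomorphic, and it is real on $D\cap\R$. When $\Delta(E)\ne\pm2$, we write $M=(M_{ij})$ in an eigenbasis $e_1,e_2$ of $P(E)$. If $E\notin\sigma(H_p)$, we take $e_1$ to be the expanded vector.

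Let $E\in D\setminus\sigma(H_p)$. Since $\omega'$ has the future of $p$, the vectors over $\omega'$ with square summable forward orbit are the multiples of $e_2$. The matrices $H^u_{T^{-k}p,T^{-k}\omega}$ are bounded, so by \eqref{e:hu} the vectors with square summable backward orbit are the multiples of $Me_1$. As $B^E$ is bounded,
\begin{equation}\label{e:eig}
E\text{ is an eigenvalue of }H_\omega\iff M_{11}(E)=0.
\end{equation}

\emph{Step 1: $M_{12}M_{21}=0$ whenever $\Delta\ne\pm2$.} At the energy $E_n$ we have
$$
(H^{u,k}_{p,\omega})^{-1}Z_n(\omega)=\hat A_{-k}(p)^{-1}Z_n(T^{-k}\omega),\qquad Z_n(p)=\hat A_{-k}(p)^{-1}Z_n(T^{-k}p).
$$
A matrix $g\in\SL(2,\C)$ acts on $\CP$ with Lipschitz constant $\|g\|^2$. So these two sets are at distance $O(e^{(\vartheta-\gamma)k})$, and letting $k\to\infty$ gives $Z_n(\omega)=H^u_{p,\omega}Z_n(p)$. Therefore
$$
M(E_n)Z_n(p)=Z_n(\omega')=Z_n(p).
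$$
The matrix $P(E_n)$ also preserves $Z_n(p)$. Its trace is not zero, so it does not exchange two points, and $Z_n(p)$ consists of eigendirections of $P(E_n)$. Thus $M(E_n)$ fixes one of the two eigendirections or exchanges them.

An exchange is equivalent to $M_{11}=M_{22}=0$, and hence to $\tr M=\tr(PM)=0$. If this happened for infinitely many $n$, it would happen throughout $D$, and by \eqref{e:eig} $H_\omega$ would have non-real eigenvalues. So the holomorphic function
$$
\det(PM-MP)=(\Delta^2-4)M_{12}M_{21}
$$
vanishes at $E_n$ for all large $n$, and therefore on $D$.

\emph{Step 2: $M$ commutes with $P$ on $D$.} By Step~1, $M_{11}M_{22}=1$. By \eqref{e:eig}, $H_\omega$ has no eigenvalue in $D\setminus\sigma(H_p)$. Its potential is asymptotic at both ends to translates of the potential of $p$, so its essential spectrum lies in $\sigma(H_p)$. Thus $\sigma(H_\omega)\cap D\subseteq\sigma(H_p)$ for every loop. By Subsection~\ref{ss:spec}(a), $\Sigma\cap D\subseteq\sigma(H_p)$, and so $E_0\in\sigma(H_p)$.

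Consequently $D$ contains a real interval on which $|\Delta|<2$. There we may take $e_2=\bar e_1$, and since $M$ is real, $M_{21}=\overline{M_{12}}$. By Step~1 both entries vanish. So $PM=MP$ on this interval, and hence on $D$.

\emph{Step 3: $f\circ T^r=f$.} Put $G(E)=B^E(\omega')^{-1}B^E(p)$, which is holomorphic on all of $\CU$. For $E\in D\setminus\R$, Step~2 shows that $Me_1$ is a multiple of $e_1$. By the discussion preceding \eqref{e:eig}, this gives
$$
G(E)w^\pm(E,p)=w^\pm(E,\omega').
$$
This identity extends to the connected set $\CU\setminus\hat\Sigma$. For $E\in\C\setminus\hat\Sigma$, let $\Lambda(E)$ be the matrix that acts on $w^-(E,\omega')$ as $\lambda(E)^{-1}$ and on $w^+(E,\omega')$ as $\lambda(E)$. It is holomorphic, and on $\CU\setminus\hat\Sigma$ it equals $G(E)A^E_r(p)^{-1}G(E)^{-1}$. So $\Lambda$ extends to an entire function, and so does $N(E)=A^E_r(\omega')\Lambda(E)$.

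By \eqref{e:weyl} and $\lambda(E)/E^r\to1$,
$$
N(E)v^\pm(E,\omega')=(1+o(1))\,v^\pm(E,T^r\omega')\quad\text{as }E\to\infty.
$$
The vectors $v^-,v^+$ tend to the standard basis, so $N(E)\to I$. By Liouville's theorem, $N\equiv I$. Hence
$$
w^-(E,T^r\omega')=N(E)w^-(E,\omega')=w^-(E,\omega').
$$
By Subsection~\ref{ss:spec}(d), $f\circ T^r=f$ at the points $T^{-k}\omega'$, $k\ge1$. As the loop varies, these points are dense in $\Omega$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:finite}]
By Proposition~\ref{p:main}, $\CF\cap\Sigma$ is finite. By Lemma~\ref{l:states}, $L$ is positive and continuous on the open set $J\setminus\CF$, which contains the rest of $\Sigma$. It is also positive and continuous on $\R\setminus\Sigma$.
\end{proof}

\section{Vanishing of the Lyapunov Exponent}\label{s:van}

In both constructions we may assume $\beta\ge1$. We give the spaces $C^\beta$ the norm $\|g\|=\|g\|_\infty+\sup_{\omega\ne\omega'}|g(\omega)-g(\omega')|/d(\omega,\omega')^\beta$. They are Banach algebras, and they contain the indicator functions of clopen sets.

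\subsection{Vanishing on an Infinite Set}

\begin{proof}[Proof of Theorem~\ref{t:infinite}]
Put $\kappa=e^\beta$ and $Q=3\kappa>8$. The operator $Ug=g\circ T$ on $C^\beta(\Omega,\R)$ satisfies $\|U^{\pm1}\|\le\kappa$. We will find $f$, infinitely many energies $E_n$, and non-zero functions $\phi_n\in C^\beta(\Omega,\R)$ with
\begin{equation}\label{e:phi}
(U+U^{-1}+f)\phi_n=E_n\phi_n.
\end{equation}
This suffices. Indeed, for $\omega$ in the non-empty open set $\{\phi_n\ne0\}$, the sequence $k\mapsto\phi_n(T^k\omega)$ is a bounded non-trivial solution at the energy $E_n$. If $L(E_n)$ were positive, Oseledets' theorem would exclude such a solution for almost every $\omega$.

\emph{Step 1: the wells.} Let $q$ be a non-periodic point homoclinic to a periodic orbit. Its orbit accumulates only on that periodic orbit. So there is $n_0\ge1$ such that the ball $W=\{\omega:d(\omega,q)\le e^{-n_0}\}$ contains no point $T^kq$ with $k\ne0$. Let $S_m=\{\omega:d(\omega,q)=e^{-m}\}$, and let $\CN$ be the set of $m\ge n_0$ with $S_m\neq\varnothing$. It is infinite because $\Omega$ has no isolated points. Below, $m$ and $n$ range over $\CN$. The indicator function $\chi_m$ of $S_m$ satisfies $\|\chi_m\|\le2\kappa^m$. If $\omega\in S_m$ and $0<|k|\le m-n_0$, then $d(T^k\omega,T^kq)\le e^{-n_0}$, and so
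\begin{equation}\label{e:sparse}
T^k\omega\notin W.
\end{equation}

For small $\eta>0$, define $t_n\in(0,2\eta)$ and $E_n$ by
$$
t_n^{-1}-t_n=\frac1{\eta(1+Q^{-n})},\qquad E_n=t_n+t_n^{-1}.
$$
The $E_n$ are distinct, and
\begin{equation}\label{e:res}
(E_n-U-U^{-1})^{-1}=\eta(1+Q^{-n}+K_n),\qquad K_n=(1+Q^{-n})\sum_{k\ne0}t_n^{|k|}U^k.
\end{equation}
Let $\mathcal I\subseteq C^\beta(\Omega,\R)$ be the closed ideal of functions vanishing off $W$. By \eqref{e:sparse}, only the terms with $|k|>m-n_0$ contribute to $\chi_mK_n\psi$ when $\psi\in\mathcal I$. Since $m-n_0+1\ge m/n_0$, we can fix $\eta$ so small that for all $m,n$ and $\psi\in\mathcal I$,
\begin{equation}\label{e:K}
\|\chi_mK_n\psi\|\le16\kappa^m(2\kappa\eta)^{m-n_0+1}\|\psi\|\le(10Q)^{-2m}\|\psi\|.
\end{equation}

\emph{Step 2: tuning.} Consider the complete metric space of sequences $h=(h_m)$ in $C^\beta(\Omega,\R)$ with $h_m=\chi_mh_m$ and $|h|:=\sup_mQ^m\|h_m\|\le1/4$. For $m\ne n$ we have $|Q^{-m}-Q^{-n}|\ge\frac78Q^{-m}$. So $g_{mn}(h)=(Q^{-m}-Q^{-n}+h_m)^{-1}$ exists, and
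$$
\|g_{mn}(h)\|\le2Q^m,\qquad\|g_{mn}(h)-g_{mn}(h')\|\le4Q^m|h-h'|.
$$
By \eqref{e:K}, the operators $M_n(h)=\sum_{m\ne n}g_{mn}(h)\chi_mK_n$ on $\mathcal I$ satisfy
$$
\|M_n(h)\|\le\tfrac1{100},\qquad \|M_n(h)-M_n(h')\|\le\tfrac1{100}|h-h'|.
$$
Hence $\psi_n(h)=(I-M_n(h))^{-1}\chi_n$ satisfies $\|\psi_n(h)\|\le4\kappa^n$ and $\|\psi_n(h)-\psi_n(h')\|\le\kappa^n|h-h'|$.

Put $\Theta(h)_n=\chi_nK_n\psi_n(h)$. Since $Q^n(10Q)^{-2n}\kappa^n=300^{-n}$, \eqref{e:K} shows that $\Theta$ maps our space into itself and is a contraction. Let $h$ be its fixed point and let $\psi_n=\psi_n(h)$. Then $\psi_n=1$ on $S_n$, and
\begin{equation}\label{e:BS}
(Q^{-m}-Q^{-n}+h_m)\psi_n=K_n\psi_n\quad\text{on }S_m,\text{ for all }m,n.
\end{equation}
For $m\ne n$ this follows from the definition of $\psi_n$. For $m=n$ it is the equation $\Theta(h)=h$.

\emph{Step 3: the potential.} The series $w=1+\sum_m(Q^{-m}\chi_m+h_m)$ converges in $C^\beta$, and $w\ge1$. Set $f=\chi_W/(\eta w)\in C^\beta(\Omega,\R)$. It is not periodic, since $f(T^kq)\ne0$ only for $k=0$. Let $\phi_n=(E_n-U-U^{-1})^{-1}\psi_n\ne0$. By \eqref{e:res} and \eqref{e:BS}, $\phi_n=\eta w\psi_n$ on each $S_m$, and by continuity on all of $W$. Thus $f\phi_n=\psi_n$ on $\Omega$, which is \eqref{e:phi}.
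\end{proof}

\subsection{Vanishing on an Interval}

The absence of a fixed point enters only through the following marker lemma.

\begin{lemma}\label{l:marker}
Suppose $T$ has no fixed point. There is a clopen set $Y$ that meets every orbit and whose first return time $\tau$ takes values in $\{2,3\}$. Moreover, there are points $p\in Y$ and $q\notin Y$ with $q\in W^s_\loc(p)$.
\end{lemma}

\begin{proof}
Take $p$ periodic and $q\in W^s_\loc(p)$ not periodic. Each one-point set is disjoint from its image under $T$, and so is $\{p,Tq\}$. We can therefore cover $\Omega$ by clopen sets $W_1,\dots,W_k$ with $W_i\cap TW_i=\varnothing$ and $\{p,Tq\}\subseteq W_1$. Put
$$
Y_1=W_1,\qquad Y_{i+1}=Y_i\cup\big(W_{i+1}\setminus(TY_i\cup T^{-1}Y_i)\big),\qquad Y=Y_k.
$$
Then $Y\cap TY=\varnothing$ and $\Omega=T^{-1}Y\cup Y\cup TY$, so $\tau\in\{2,3\}$. Finally, $q\notin Y$ because $Tq\in Y$.
\end{proof}

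\begin{proof}[Proof of Theorem~\ref{t:interval}]
Let $R:Y\to Y$ be the first return map and let $\mathcal X=C^\beta(Y,\R)$. The map $R$ is bi-Lipschitz, so $Sg=g\circ R^{-1}$ is an automorphism of $\mathcal X$. Choose $\kappa\geq1$ with $\|S^{\pm1}\|\le\kappa$. The function $f$ will depend on a small $\eps>0$ and on $b,c\in\mathcal X$, close to $0$ and $1$ respectively.

\emph{Step 1: eliminating the sites outside $Y$.} For $\omega\in Y$ put
\begin{align*}
f(T\omega)&=-(\eps c(\omega))^{-2}&&\text{if }\tau(\omega)=2,\\
f(T\omega)=f(T^2\omega)&=-(\eps c(\omega))^{-1}&&\text{if }\tau(\omega)=3.
\end{align*}
Write $E=\eps^2z$ with $z$ bounded. The equations $H_\omega u=Eu$ at the sites $1,\dots,\tau-1$ are equivalent to
$$
u(1)=\sigma u(0)+\eps^2t\,u(\tau),\qquad u(\tau-1)=\eps^2t\,u(0)+\sigma u(\tau),
$$
where
\begin{align*}
t&=\frac{c^2}{1+\eps^4c^2z},&\sigma&=\eps^2t&&\text{on }\{\tau=2\},\\
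t&=\frac{c^2}{(1+\eps^3cz)^2-\eps^2c^2},&\sigma&=\frac{\eps c(1+\eps^3cz)}{(1+\eps^3cz)^2-\eps^2c^2}&&\text{on }\{\tau=3\}.
\end{align*}
Let $\sigma_0\in\mathcal X$ be the value of $\sigma$ at $z=0$, and write $\sigma=\sigma_0+\eps^2\rho$. On each of the two sets, $t$ and $\rho$ are rational functions of $(\eps,c,z)$ whose denominators equal $1$ at $\eps=0$. At $\eps=0$ we have $t=c^2$ and $\rho=0$.

Complete the definition of $f$ by setting
$$
f=\eps^2b-\sigma_0-S\sigma_0\quad\text{on }Y.
$$
Then $f\in C^\beta(\Omega,\R)$. For small $\eps$ we have $|f|\le1$ on $Y$ and $f\le-2$ off $Y$, so $f(p)\ne f(q)$. A continuous periodic function is constant on local stable sets, so $f$ is not periodic.

Fix $\omega\in Y$. Let $u_j$ be the value of $u$ at the $j$th return to $Y$, and let $t_j,\rho_j,b_j$ be the values of $t,\rho,b$ at $R^j\omega$. After division by $\eps^2$, the remaining equations read
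\begin{equation}\label{e:jac}
t_ju_{j+1}+t_{j-1}u_{j-1}+(b_j+\rho_j+\rho_{j-1})u_j=zu_j.
\end{equation}
The associated Riccati equation, for $w_j=t_ju_{j+1}/u_j$, is
\begin{equation}\label{e:ric}
w+S(t^2/w)+b+\rho+S\rho-z=0.
\end{equation}

\emph{Step 2: solving the Riccati equation at all energies at once.} Put $\varrho=\sqrt{2\kappa}$. Let $\CW$ be the real Banach algebra of Laurent series $\sum_{k\in\Z}g_k\zeta^k$ with $g_k\in\mathcal X$ and finite norm $\sum_k\|g_k\|\varrho^{|k|}$. Let $S$ act on the coefficients, and substitute $z=\zeta+\zeta^{-1}$. The left-hand side of \eqref{e:ric} is then a smooth $\CW$-valued function of $(\eps,w,c,b)\in\R\times\CW\times\mathcal X\times\mathcal X$ near $(0,\zeta,1,0)$. It vanishes at this point, and its derivative there with respect to $(w,c,b)$ is
\begin{equation}\label{e:lin}
(\dot w,\dot c,\dot b)\mapsto(1-N)\dot w+4\zeta^{-1}S\dot c+\dot b,\qquad N=\zeta^{-2}S.
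\end{equation}

We claim that \eqref{e:lin} has a bounded right inverse. Let $x=g\zeta^k$ be a monomial and let $m=\lceil k/2\rceil$. Then $N^mx$ lies in $\mathcal X$ or in $\zeta^{-1}\mathcal X$, so it has the form $\dot b$ or $4\zeta^{-1}S\dot c$. Moreover $x=(1-N)y+N^mx$, where
$$
y=\sum_{0\le i<m}N^ix\ \text{ if }m\ge0,\qquad y=-\sum_{m\le i<0}N^ix\ \text{ if }m<0.
$$
For $i$ between $0$ and $m$ inclusive, $|k-2i|\le|k|-2|i|+2$. Hence
$$
\|N^ix\|\le\kappa^{|i|}\varrho^{|k-2i|}\|g\|\le\varrho^22^{-|i|}\|x\|.
$$
So $y$ and $N^mx$ are bounded by a fixed multiple of $\|x\|$. Summing over monomials proves the claim.

By the implicit function theorem, \eqref{e:ric} has a solution $(w,c,b)$ for all small $\eps$, and it tends to $(\zeta,1,0)$ as $\eps\to0$. We define $f$ using these $b$ and $c$.

\emph{Step 3: all solutions are bounded.} Evaluate at $\zeta=e^{i\theta}$ with $0<\theta<\pi$. Then $z=2\cos\theta$, the functions $t$ and $\rho$ are real, and $t$ is close to $1$. Write $w-\zeta=\sum_kg_k\zeta^k$. The $g_k$ are real, $|\sin k\theta|\le|k|\sin\theta$, and $\sum_k|k|\,\|g_k\|\le C\|w-\zeta\|$. So we can fix $\eps>0$ such that
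$$
\tfrac12\sin\theta\le\im w\le2\sin\theta\quad\text{on }Y,\text{ for all }\theta\in(0,\pi).
$$
Put $w_j=w(R^j\omega)$, and define $u_0=1$ and $u_{j+1}=u_jw_j/t_j$ for $j\in\Z$. By \eqref{e:ric}, $u$ solves \eqref{e:jac}. The imaginary part of \eqref{e:ric} shows that $|u_j|^2\im w_j$ does not depend on $j$. Hence $|u_j|\le2$ for all $j$. Since $u_1/u_0\notin\R$, the bounded solutions $u$ and $\bar u$ are linearly independent.

By Step~1, all solutions of $H_\omega u=Eu$ are therefore bounded for $E\in I=(-2\eps^2,2\eps^2)$. This holds for $\omega\in Y$, and so for all $\omega\in\Omega$. The spectral claims follow from subordinacy theory: an open interval on which all solutions are bounded lies in the spectrum and carries no singular spectrum \cite{G,Sim}.
\end{proof}

\section{Large Deviations}\label{s:ldt}

Let $\mu$ be the equilibrium state of a H\"older continuous function, and let $f$ be $s$-bunched. The measure $\mu$ is ergodic and fully supported. It has the bounded distortion property of \cite{ADZ1,ADZ2}, and hence a local product structure \cite[Section~3]{ADZ1}. There is a continuous $g>0$ on $\Omega^+$ with $\sum_{Ty'=y}g(y')=1$ such that $\mu^+$ is the only stationary probability measure of the Markov chain that moves from $y$ to its preimage $y'$ with probability $g(y')$; see \cite{PP}. The next proof is the classical argument for Markov--Feller chains with a unique stationary measure; compare \cite{BQ,ADZ2}.

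\begin{prop}\label{p:ldt}
Let $I\subseteq J\setminus\CF$ be compact. For each $\eps>0$ there are $C,c>0$ such that for all $E\in I$ and $n\ge1$,
\begin{equation}\label{e:ldt}
\mu\Big\{\omega:\Big|\frac1n\log\|A^E_n(\omega)\|-L(E)\Big|>\eps\Big\}\le Ce^{-cn}.
\end{equation}
\end{prop}

\begin{proof}
Consider the Markov chain $X_k=(y_k,v_k)$ on $\Omega^+\times\RP$ that moves from $(y,v)$ to $(y',\hat A^E(y')^{-1}v)$ with probability $g(y')$, where $Ty'=y$. Its transition operator $\mathcal Q_E$ preserves continuous functions and depends continuously on $E$.

A stationary measure projects to $\mu^+$, so it has the form $\int m_y\,d\mu^+(y)$. Stationarity then says that $m_{y'}=\hat A^E(y')^{-1}_*m_{Ty'}$ almost everywhere. Thus stationary measures correspond to $s$-states. By Lemma~\ref{l:states}(c) there is exactly one, and the function $\Phi_E(y,v)=-\log\|\hat A^E(y)v\|$, with $\|v\|=1$, has mean $L(E)$ with respect to it. It follows that
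$$
\frac1N\sum_{k=1}^N\mathcal Q_E^k\Phi_E\to L(E)\quad\text{uniformly on }I\times\Omega^+\times\RP.
$$
Otherwise, a limit of averaged laws of the chain, along energies $E_i\to E$, would be a stationary measure at $E$ giving $\Phi_E$ a mean other than $\lim L(E_i)=L(E)$.

Fix $N$ for which the error is at most $\eps/4$. The sums of $\Phi_E(X_k)$ over consecutive blocks of length $N$ are bounded. Their conditional expectations, given the earlier states, are within $N\eps/4$ of $NL(E)$. By Azuma's inequality, the probability that
$$
\frac1n\sum_{k=1}^n\Phi_E(X_k)=\frac1n\log\|\hat A^E_n(y_n)^{-1}v_0\|
$$
differs from $L(E)$ by more than $\eps/2$ is at most $Ce^{-cn}$, uniformly in $E\in I$ and $X_0$. Let $y_0$ have law $\mu^+$, so that $y_n$ does too, and let $v_0$ be either standard basis vector. Since $\|\hat A_n^{-1}\|=\|\hat A_n\|$ and $B^E$ is bounded, \eqref{e:ldt} follows.
\end{proof}

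\begin{proof}[Proof of Theorem~\ref{t:loc}]
We use \cite[Theorem~2.12]{ADZ2}, which states the following. Let $\mu$ have the bounded distortion property and let $f$ be H\"older continuous. Suppose that $\inf_IL>0$ and that \eqref{e:ldt} holds on $I$ for every $\eps>0$. Then almost surely the spectrum of $H_\omega$ in $I$ is pure point, with exponentially decaying eigenfunctions.

By Lemma~\ref{l:states} and Proposition~\ref{p:ldt}, this applies to every compact interval in $J\setminus\CF$. Countably many such intervals cover $\Sigma\setminus\CF$. The set $\Sigma\cap\CF$ is finite by Proposition~\ref{p:main}, and a fixed energy is almost surely not an eigenvalue \cite{DF}.
\end{proof}

\section{Applications}\label{s:appl}

We begin with the maps $x\mapsto kx$ of $\R/\Z$, $k\ge2$, with Lebesgue measure. They are coded by the one-sided full shift with the uniform Bernoulli measure. A non-constant H\"older function on the circle lifts to a non-periodic H\"older function on the two-sided shift that depends only on the future. As in \cite{DK,ADZ2}, we let $H_\omega$ be the corresponding whole-line operators. Theorems~\ref{t:finite} and~\ref{t:loc} give the following.

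\begin{coro}
Let $f:\R/\Z\to\R$ be H\"older continuous and non-constant, and let $\lambda\ne0$. For the potentials $\lambda f(k^nx)$, the Lyapunov exponent is positive and continuous away from a finite set of energies. The whole-line operators almost surely have pure point spectrum with exponentially decaying eigenfunctions.
\end{coro}

In \cite{ADZ1,ADZ2}, finiteness and localization for these maps require $\lambda$ to be small. In the same way, our two theorems apply to every non-periodic locally constant function of an irreducible Markov chain, whether or not the chain has a fixed point.

In the opposite direction, consider the subshift on three symbols with transition matrix
$$
\begin{pmatrix}0&1&0\\1&0&1\\1&0&0\end{pmatrix},
$$
together with a fully supported Markov measure. It has cycles of lengths $2$ and $3$ and no fixed point. The chain is mixing. Hence H\"older functions have exponentially decaying correlations, and every non-trivial factor has positive entropy. Theorem~\ref{t:interval} yields the following.

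\begin{coro}
There is a bounded stationary potential on $\Z$, which is a Lipschitz function of a mixing finite Markov chain and has positive entropy and exponentially decaying correlations, such that the spectrum contains an interval in which it is purely absolutely continuous for every realization.
\end{coro}

Avila \cite{A} showed that absolutely continuous spectrum is compatible with weak mixing, and raised the question of whether some natural condition on the dynamics excludes it. By the corollary, neither exponential mixing nor positive entropy does. This is consistent with Kotani's theorem that such potentials are deterministic: in the example, each value of the potential may depend, with exponentially small weights, on the entire future of the chain.

\end{document}
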